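\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fitt}{\operatorname{Fitt}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\tW}{{\widetilde W}}
\newcommand{\tV}{{\widetilde V}}
\newcommand{\tD}{{\widetilde D}}
\newcommand{\hA}{\widehat A}
\newcommand{\BC}{\mathbf C}
\newcommand{\BF}{\mathbf F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CF}{\mathcal F}
\newcommand{\CO}{\mathcal O}
\newcommand{\Ga}{\mathfrak a}
\newcommand{\Gb}{\mathfrak b}
\newcommand{\Gc}{\mathfrak c}
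\newcommand{\Gf}{\mathfrak f}
\newcommand{\Gm}{\mathfrak m}
\newcommand{\Gp}{\mathfrak p}
\newcommand{\Gq}{\mathfrak q}
\newcommand{\Gs}{\mathfrak s}

\title{Quotients of reflection groups in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{quotation}
{\flushleft \bf Abstract.} {\small We determine, over any field, when a quotient $\tW/G$ of a linear group with polynomial invariants again has polynomial invariants on a representation containing $\tV/G$. The complete intersection hypothesis in the criterion of Bessis, Bonnaf\'e and Rouquier becomes a conclusion. For the modular case we prove Broer's direct summand conjecture.}
\end{quotation}

\section{Introduction}

A quotient $W=\tW/G$ of a reflection group $\tW\subset\GL(\tV)$ acts on the variety $\tV/G$. This variety is singular in general. One therefore embeds it equivariantly in a representation $V$ of $W$, and asks whether $W$ is a reflection group on $V$.

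Take for instance $\dim\tV=2$ and $G=\{\pm1\}$, so that $\tV/G$ is a quadric cone in a space $V$ of dimension $3$. Over $\BC$, the group $W$ is generated by reflections exactly when it fixes the equation of the cone. In odd characteristic $p$, consider the two groups
$$\SL_2(\BF_p)\ \subset\ \{g\in\GL_2(\BF_p)\mid \det g=\pm1\}.$$
Both have polynomial invariants, and both fix the equation. Yet the quotient of the second has polynomial invariants on $V$, and the quotient of the first does not. What distinguishes them? What part do the singularities of $\tV/G$ really play?

\smallskip
Let $A=k[V]$ and let $I$ be the ideal of $\tV/G$. When $k$ has characteristic zero and $V$ is the tangent space at the origin, Bessis, Bonnaf\'e and Rouquier \cite[Th\'eor\`eme 3.2]{BBR} proved that $W$ is a reflection group on $V$ if and only if two conditions hold: $\tV/G$ is a complete intersection, and $W$ acts trivially on $I/A_+I$. The later studies \cite{AW,Wa} specialise to the case where $G$ is generated by reflections.

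We show that the first condition is superfluous. \emph{The group $W$ is a reflection group on $V$ if and only if it acts trivially on $I/A_+I$, and $\tV/G$ is then automatically a complete intersection} (Corollary \ref{tame}). This holds as soon as $\tW$ has polynomial invariants and $|W|$ is invertible in $k$.

The example above shows that a different criterion is needed in general. Our main result (Theorem \ref{main}) holds for every field, every $\tW$ with polynomial invariants, every normal subgroup $G$ and every equivariant graded embedding $\tV/G\subset V$. It says that the following are equivalent:
\begin{itemize}
\item $W$ has polynomial invariants on $V$;
\item $I$ is generated by invariants, and every invariant of $\tW$ extends to an invariant of $W$ on $V$;
\item for each reflecting hyperplane $H$ of $\tW$, the image in $W$ of the pointwise stabiliser $\tW_H$ has polynomial invariants on $V$.
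\end{itemize}
The question is thus decided in codimension one. Again $\tV/G$ is then a complete intersection, although it is not assumed to be even Cohen--Macaulay. These conclusions hold in particular whenever $\tW\to W$ sends each reflection to a reflection or to $1$ (Corollary \ref{morphism}).

\smallskip
The difficulty in the modular case is that generation by reflections does not imply polynomial invariants. Broer \cite{Br1} conjectured that it does when $A^W$ is a direct summand of $A$. We prove this conjecture in part 3 (Theorem \ref{broer}). Among the cases previously known are irreducible groups \cite{Br2} and, by recent work of Chen \cite{Ch}, $p$-groups, for which it is the conjecture of Shank and Wehlau \cite{SW}. See \cite{Ch} for other cases. That paper announces a separate treatment of Broer's conjecture, which we have not seen. Our proof uses no classification and none of these special cases. Its main tool is a variant of the ideal of generalised invariants of Kac and Peterson \cite{KP}.

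In part 4 we show that the codimension one condition forces $A^W$ to be a direct summand, and we deduce the main theorem. The last part gives examples which show that the statements cannot be simplified in the modular case.

\section{Preliminaries}

Let $k$ be a field of characteristic $p\ge0$. An integer is called \emph{prime to $p$} if it is nonzero in $k$. The hypotheses and conclusions of Theorems \ref{broer} and \ref{main}, and of their corollaries, are unchanged by extension of scalars. We therefore assume that $k$ is algebraically closed.

\subsection{}
Let $V$ be a finite dimensional vector space, $A=k[V]$, and $A_+$ the ideal of the origin. Let $W$ be a finite subgroup of $\GL(V)$ and $\pi:V\to V/W$ the quotient map. The pointwise stabiliser of $E\subset V$ is written $W_E$. If $E$ is an irreducible subvariety, then $W_E=W_v$ for all $v$ in a dense open subset of $E$.

A \emph{reflection} is an element of finite order whose fixed space is a hyperplane; transvections are allowed. The set of these hyperplanes, for the reflections in $W$, is $\CA(W)$. We call $W$ \emph{coregular} if $A^W$ is a polynomial algebra. For the following theorem, see \cite{Se} and \cite{Ben}.

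\begin{thm}[Shephard--Todd, Chevalley, Serre]\label{stc}
The group $W$ is coregular if and only if $V/W$ is smooth at $\pi(0)$, if and only if $A$ is free over $A^W$. A coregular group is generated by reflections. The converse holds when $|W|$ is prime to $p$.
\end{thm}

We also use the \emph{degree criterion}: if $\dim V$ homogeneous invariants have $0$ as their only common zero, and if the product of their degrees is $|W|$, then they generate $A^W$. Indeed, they generate a normal ring over which $A$ is finite of rank $|W|$.

Finally, we use two standard facts on finite modules over normal affine domains. A map between reflexive modules is bijective if it is so at all primes of height one. Reflexivity does not depend on whether a module is viewed over the larger or the smaller ring of a finite extension.

\subsection{}\label{splitdef}
We call $W$ \emph{split} if there is an $A^W$-linear retraction $A\to A^W$. It can then be chosen of degree $0$. Coregular groups are split, since $1$ belongs to a homogeneous basis of $A$ over $A^W$.

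The values of all $A^W$-linear maps $A\to A^W$ form a homogeneous ideal, namely the image of the evaluation at $1$ on $\Hom_{A^W}(A,A^W)$. So $W$ is split as soon as one such value lies outside $A_+$. This can be tested after completion at the origin.

\subsection{}
Let $v\in V$. Write $\hA_v$ for the completion of $A$ at $v$, and $\CO_v$ for the completion of $A^W$ at $\pi(v)$. Then
\begin{equation}\label{slice}
A\otimes_{A^W}\CO_v=\prod_{u\in Wv}\hA_u
\qquad\text{and}\qquad \CO_v=(\hA_v)^{W_v},
\end{equation}
the second equality following from the flatness of $\CO_v$. The group $W$ permutes the factors transitively. Translation by $v$ commutes with $W_v$, so it identifies $\CO_v\subset\hA_v$ with the completion at the origin of $A^{W_v}\subset A$.

The next two lemmas are known (cf.\ \cite{Se,Ke,Br1}). We include their short proofs.

\begin{lemma}\label{local}
\begin{itemize}
\item[(i)] The group $W_v$ is coregular if and only if $V/W$ is smooth at $\pi(v)$, if and only if $A$ is free over $A^W$ in a neighbourhood of $\pi(v)$.
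\item[(ii)] If $V/W$ is regular at the generic point of $\pi(V^W)$, then $W$ is coregular. This is the case when $V^W$ is a hyperplane.
\item[(iii)] If $W$ is split, so is $W_v$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) follows from (\ref{slice}) and Theorem \ref{stc}. In (ii), the variety $V/W$ is smooth at $\pi(v)$ for some $v\in V^W$, and $W_v=W$. The case of a hyperplane follows from the normality of $V/W$.

For (iii), a retraction gives an $\CO_v$-linear map $\prod_u\hA_u\to\CO_v$ sending $1$ to $1$. It sends the identity of some factor to a unit. As all factors are isomorphic over $\CO_v$, the extension $\CO_v\subset\hA_v$ splits. We conclude by \S\ref{splitdef}.
\end{proof}

\begin{lemma}\label{index}
Suppose $W$ is split, and let $N$ be the subgroup generated by its reflections. Then $N$ is split and $[W:N]$ is prime to $p$.
\end{lemma}

\begin{proof}
The group $W/N$ acts freely on $V/N$ outside a closed subset of codimension at least $2$. By reflexivity, $\Hom_{A^W}(A^N,A^W)$ is the free $A^N$-module generated by $\Tr=\sum_{w\in W/N}w$. By adjunction, a retraction $A\to A^W$ can be written $\Tr\circ\lambda$, with $\lambda:A\to A^N$ linear over $A^N$. Evaluating $\Tr(\lambda(1))=1$ at the origin gives $[W:N]\cdot\lambda(1)(0)=1$. Both assertions follow.
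\end{proof}

\subsection{}
Let $s$ be a reflection and $\alpha_s$ a linear form defining its hyperplane. The operator $\partial_s=(s-1)/\alpha_s$ on $A$ is $A^s$-linear, of degree $-1$.

\begin{lemma}\label{demazure}
The algebra $A$ is free over $A^s$. An ideal of $A$ is stable under $\partial_s$ if and only if it is generated by $s$-invariants.
\end{lemma}

\begin{proof}
Let $m$ be the order of $s$. Choose a linear form $y$ with $\partial_sy=1$, taking $y\in k\alpha_s$ if $s$ is diagonalisable. By the degree criterion, $A^s$ is generated by the invariant linear forms and by $\prod_{i=1}^m s^i(y)$. Hence $1,y,\dots,y^{m-1}$ is a basis of $A$ over $A^s$. For $0<j<m$ we have
$$\partial_s(y^j)\in c_jy^{j-1}+\sum_{i<j-1}A^sy^i\qquad\text{with } c_j\in k^\times.$$
Indeed $c_j=(\zeta^j-1)/(\zeta-1)$ if $s(y)=\zeta y$, while $c_j=j$ and $m=p$ if $s$ is a transvection.

Let $f=\sum_{j\le d}a_jy^j$, with $a_j\in A^s$ and $d<m$, belong to a $\partial_s$-stable ideal. Then $\partial_s^df=c_1\cdots c_d\,a_d$. So $a_d$ lies in the ideal, and by descending induction so do all the $a_j$. The converse holds because $\partial_s$ is $A^s$-linear.
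\end{proof}

\section{Split reflection groups}

We keep the above notation, with the standard grading on $A$. The aim of this part is to prove that a split group generated by reflections is coregular. The proof is by induction on the order. We first control the stabilisers of points, and then pass from the proper stabilisers to the whole group.

\subsection{Stabilisers}
Steinberg's theorem \cite{St}, that stabilisers in a complex reflection group are reflection groups, fails in characteristic $p$. We need a substitute. The trivial action on $\Tor$ in the next proof is in the spirit of the arguments of Chevalley and Serre (cf.\ also \cite[\S2]{Ch}).

\begin{lemma}\label{divis}
Suppose $W$ is generated by reflections. Let $\Gc$ be a proper homogeneous ideal of finite codimension, stable under $\partial_s$ for every reflection $s\in W$. If $P\subset W$ is a subgroup of order prime to $p$, then $|P|$ divides $\dim_k A/\Gc$.
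\end{lemma}

\begin{proof}
Put $M=A/\Gc$. For each reflection $s$, Lemma \ref{demazure} shows that $\Gc$ is $s$-stable and that $M=A\otimes_{A^s}(A^s/\Gc^s)$. Tensoring an $A^s$-free resolution of $A^s/\Gc^s$ with $A$, we see that $s$ acts trivially on $\Tor^A_*(M,k)$. Hence $W$ acts trivially.

Since $|P|$ is prime to $p$, the minimal free resolution of $M$ can be chosen $P$-equivariant. Its terms are then direct sums of shifts of $A$, with the usual action of $P$. Taking $P$-invariants is exact. So there is a polynomial $\chi(t)$ such that the Hilbert series satisfy
$$h_M(t)=\chi(t)\,h_A(t),\qquad h_{M^P}(t)=\chi(t)\,h_{A^P}(t).$$
As $t\to1$, the quotient $h_A/h_{A^P}$ tends to the rank $|P|$ of $A$ over $A^P$. Therefore $\dim M=|P|\dim M^P$.
\end{proof}

\begin{prop}\label{steinberg}
Suppose $W$ is generated by reflections. Let $v\in V$, and let $N$ be the subgroup generated by the reflections in $W_v$. If $N$ is coregular, then no prime other than $p$ divides $[W_v:N]$.
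\end{prop}

\begin{proof}
Let $\Gm_v$ be the maximal ideal of $v$, and let $\Gb_v=(\Gm_v\cap A^N)A$. This ideal is $\Gm_v$-primary and $W_v$-stable. It has codimension $|N|$, because $A$ is free over $A^N$. For $u=wv$ put $\Gb_u=w(\Gb_v)$. The ideal $\Ga=\bigcap_{u\in Wv}\Gb_u$ is $W$-stable, of codimension $|W|/[W_v:N]$.

Let $s\in W$ be a reflection, $f\in\Ga$ and $u=wv$. If $su=u$, then $s\in wNw^{-1}$. Thus $\Gb_u$ is generated by $s$-invariants, and $\partial_sf\in\Gb_u$. If $su\ne u$, then $\alpha_s$ is invertible modulo $\Gb_u$. Since $\alpha_s\partial_sf=s(f)-f\in\Gb_u$, we again have $\partial_sf\in\Gb_u$. So $\Ga$ is stable under $\partial_s$.

Let $\Gc$ be the ideal spanned by the homogeneous components of highest degree of the elements of $\Ga$. It has the same codimension as $\Ga$. It is stable under each $\partial_s$, since these operators are homogeneous. By Lemma \ref{divis}, the order of a Sylow $\ell$-subgroup of $W$ divides $|W|/[W_v:N]$ for every prime $\ell\ne p$.
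\end{proof}

\subsection{Generalised invariants along the fixed space}
In this paragraph we assume that $W\ne1$ and that all the groups in
$$\CF=\{W_v\mid v\in V,\ v\notin V^W\}$$
are coregular. Let $\Gp$ be the ideal of $V^W$, let $c\ge1$ be its height, and put $\Gq=\Gp\cap A^W$.

Call an ideal of $A$ \emph{admissible} if, for each $P\in\CF$, it is generated by $P$-invariants. A sum of admissible ideals is admissible. So there is a largest admissible ideal $J$ contained in $\Gp$, and
$$\Gq A\subset J\subset\Gp.$$
The zero set of $\Gq A$ is $\pi^{-1}(\pi(V^W))=V^W$. Hence this is also the zero set of $J$.

The following lemma is modelled on the theorem of Kac and Peterson \cite{KP} that ideals of generalised invariants are complete intersections. What matters here is that $J$ is attached to the whole of $V^W$, not to the origin.

\begin{lemma}\label{KP}
The ideal $J$ is generated by a regular sequence of $c$ homogeneous elements.
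\end{lemma}

\begin{proof}
Homotheties, and translations by elements of $V^W$, commute with $W$ and preserve $\Gp$. By maximality they preserve $J$. In particular $J$ is homogeneous.

Let $C=k[V/V^W]$ and write $A=C[y]$, with $y=(y_1,\dots,y_d)$. If $f(y)\in J$, then $f(y+t)\in J$ for all $t\in k^d$. Since $k$ is infinite, $f(y+T)\in J[T]$ for indeterminates $T$. Substituting $T-y$ for $T$ gives $f(T)\in J[T]$. Thus $J=J_0A$, where $J_0=J\cap C$. The ideal $J_0$ is homogeneous and $C_+$-primary.

Let $g_1,\dots,g_m$ be minimal homogeneous generators of $J_0$. Let $\Gf\subset C_+$ be the ideal generated by the coefficients of all relations $\sum a_ig_i=0$ in $C$. It is the Fitting ideal $\Fitt_{m-1}(J_0)$. For $P\in\CF$, the algebra $A$ is flat over both $C$ and $A^P$, so
$$A\otimes_CJ_0\simeq J\simeq A\otimes_{A^P}J^P.$$
Fitting ideals commute with base change, hence
$$\Gf A=\Fitt_{m-1}(J)=\Fitt_{m-1}(J^P)\,A.$$
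So $\Gf A$ is admissible. It lies in $\Gp$, and therefore $\Gf\subset J\cap C=J_0$.

It follows that $J_0/J_0^2$ is free over $C/J_0$. We now apply the theorem of Ferrand and Vasconcelos \cite[Theorem 2.2.8]{BH}: in a noetherian local ring, a nonzero proper ideal of finite projective dimension with free conormal module is generated by a regular sequence. In the localisation of $C$ at $C_+$, it gives $m=c$. So the $g_i$ form a homogeneous system of parameters of $C$, and hence a regular sequence in $A$.
\end{proof}

\begin{prop}\label{step}
If moreover $W$ is split and is generated by the groups in $\CF$, then $W$ is coregular.
\end{prop}

\begin{proof}
Let $e:A\to A^W$ be a retraction of degree $0$. Let $g_1,\dots,g_c$ be generators of $J$ as in Lemma \ref{KP}, in order of nondecreasing degree. We construct homogeneous $f_1,\dots,f_c\in A^W$ with $(f_1,\dots,f_r)=(g_1,\dots,g_r)$ for all $r$.

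Let $0\le r<c$ and suppose $f_1,\dots,f_r$ have been found. Let $K$ be the ideal of $A$ which they generate, and put $g=g_{r+1}$. It suffices to prove that $g-e(g)\in K$, for we can then take $f_{r+1}=e(g)$.

Let $P\in\CF$. The ideal $J$ is generated by homogeneous $P$-invariants, and those of degree less than $\deg g$ lie in $K$. Therefore
\begin{equation}\label{congr}
g\in A^P+K.
\end{equation}
Since the groups $P$ generate $W$, the class of $g$ in $A/K$ is $W$-invariant.

Let $v\notin V^W$. By (\ref{congr}) for $P=W_v$ and by (\ref{slice}), there is $h\in\CO_v$ with $g-h\in K\hA_v$. The class of $g-h$ in
$$(A/K)\otimes_{A^W}\CO_v=\prod_{u\in Wv}\hA_u/K\hA_u$$
is $W$-invariant, and its component at $v$ is zero. Hence it is zero, that is, $g-h\in\sum_{i\le r}f_i\,(A\otimes_{A^W}\CO_v)$. Applying $e\otimes1$ gives $e(g)-h\in\sum_{i\le r}f_i\CO_v$. Consequently $g-e(g)\in K\hA_v$.

The class of $g-e(g)$ in $A/K$ is thus supported on $V^W$. But $K$ is generated by a regular sequence of length $r$. All its associated primes have height $r<c$, so none contains $\Gp$. The class is therefore zero, and the construction is complete.

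We now have $J=(f_1,\dots,f_c)$. Applying $e$ gives
$$\Gq\subset J\cap A^W=f_1A^W+\dots+f_cA^W\subset\Gq.$$
The prime $\Gq$ has height $c$ and is generated by $c$ elements, so $(A^W)_\Gq$ is regular. Lemma \ref{local}(ii) finishes the proof.
\end{proof}

\subsection{Broer's conjecture}

\begin{thm}\label{broer}
A finite linear group, over any field, is coregular if and only if it is generated by reflections and split.
\end{thm}

\begin{proof}
The conditions are necessary by Theorem \ref{stc} and \S\ref{splitdef}. We prove that they are sufficient by induction on $|W|$. By Lemma \ref{local}(ii), we may assume that $V^W$ has codimension at least $2$.

Let $v\notin V^W$, and let $N$ be the subgroup generated by the reflections in $W_v$. By Lemmas \ref{local}(iii) and \ref{index}, the group $N$ is split and $[W_v:N]$ is prime to $p$. As $N\ne W$, it is coregular by induction. Proposition \ref{steinberg} now forces $W_v=N$. So every group in $\CF$ is coregular.

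No hyperplane is contained in $V^W$, so every reflection of $W$ belongs to a group in $\CF$. These groups therefore generate $W$, and Proposition \ref{step} applies.
\end{proof}

\section{Quotients of coregular groups}

From now on $V$ carries a grading with positive weights, preserved by $W$. Coregularity does not depend on the grading. We first compare the action of $W$ on $V$ with its action on an arbitrary normal cone, and then take this cone to be $\tV/G$.

\subsection{Restriction to a normal cone}
Let $I$ be a $W$-stable homogeneous prime ideal of $A$. Assume that $R=A/I$ is normal and that $W$ acts faithfully on it. Put $Z=\Spec R$ and $S=R^W$. Then $S$ is normal and $R$ is a reflexive $S$-module of rank $|W|$. The canonical map
$$\theta:S\otimes_{A^W}A\longrightarrow R$$
is surjective.

\begin{lemma}\label{fibre}
Let $\Gs$ be a prime of $S$ and $\Gq$ its inverse image in $A^W$. Then $A_\Gq$ is free over $(A^W)_\Gq$ if and only if $\theta_\Gs$ is bijective and $R_\Gs$ is free over $S_\Gs$.
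\end{lemma}

\begin{proof}
If $A_\Gq$ is free, then $\theta_\Gs$ is a surjection from a free module of rank $|W|$ onto a module of the same rank. So it is bijective.

Conversely, the two conditions show that the fibre $A\otimes_{A^W}\kappa(\Gq)$ has dimension $|W|$ over the residue field $\kappa(\Gq)$, since this is so after extending scalars to $\kappa(\Gs)$. By Nakayama's lemma, $A_\Gq$ is generated by $|W|$ elements. Having rank $|W|$, it is free.
\end{proof}

The next lemma adapts the second half of the proof of \cite[Th\'eor\`eme 3.2]{BBR}. For related results on local rings, see \cite{Av}.

\begin{lemma}\label{down}
If $W$ is coregular, then $I=AI^W$, the map $A^W\to S$ is surjective, and $S$ is a direct summand of $R$.
\end{lemma}

\begin{proof}
Let $S'=A^W/I^W\subset S$. The $S'$-module $A/AI^W$ is free of rank $|W|$, with a basis containing $1$. Its quotient $R$ has rank $|W|\cdot[\Frac S:\Frac S']$. Hence $\Frac S=\Frac S'$ and $A/AI^W=R$. In particular $S'$ is a direct summand of $R$, and so of $S$. A complement in $S$ is torsion free of rank $0$, so $S=S'$.
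\end{proof}

\begin{thm}\label{cone}
The group $W$ is coregular on $V$ if and only if the following three conditions hold:
\begin{itemize}
\item[(a)] $W$ is generated by reflections of $V$;
\item[(b)] $S$ is a direct summand of the $S$-module $R$;
\item[(c)] for every prime divisor $D$ of $Z$, the group $W_D$ is coregular on $V$.
\end{itemize}
\end{thm}

\begin{proof}
The conditions are necessary by Theorem \ref{stc} and Lemmas \ref{down} and \ref{local}(i). Assume that they hold. If $\dim Z=0$ then $W=1$, so assume $\dim Z\ge1$. By Theorem \ref{broer}, it is enough to show that $W$ is split.

The $A$-module $\Hom_{A^W}(A,A^W)$ is reflexive of rank one. It is therefore free, since $A$ is factorial. Let $\rho$ be a generator; this is the twisted transfer of \cite{Br1}.

Let $\Gs$ be a prime of height one of $S$, let $\Gq$ be its inverse image in $A^W$, and let $D$ be a prime divisor of $Z$ above $\Gs$. Then $\Gq$ is the ideal of $\pi(D)$. By (c) and Lemma \ref{local}(i), applied at a general point of $D$, the module $A_\Gq$ is free. By Lemma \ref{fibre}, the map $\theta_\Gs$ is bijective. In particular $\ker\theta$ is a torsion $S$-module. So $1\otimes\rho:S\otimes_{A^W}A\to S$ factors through a map $\bar\rho:R\to S$.

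By the choice of $\rho$, the bilinear form $\rho(ab)$ is perfect on the free module $A_\Gq$. By base change, $\bar\rho(ab)$ is perfect on $R_\Gs$. This holds for every $\Gs$ of height one. By reflexivity, the map
$$R\longrightarrow\Hom_S(R,S),\qquad r\longmapsto\bar\rho(r\,\cdot\,)$$
is bijective.

Condition (b) now provides $r\in R$ with $\bar\rho(r)=1$. If $a\in A$ lifts $r$, then $\rho(a)\in1+I$, so $\rho(a)\notin A_+$. Hence $W$ is split, by \S\ref{splitdef}.
\end{proof}

\subsection{The criterion}
Let $\tW\subset\GL(\tV)$ be a finite coregular group, $G$ a normal subgroup, and $q:\tW\to W=\tW/G$ the quotient map. Put $B=k[\tV]$. Fix a graded representation $V$ of $W$ with positive weights, and an equivariant surjection of graded algebras
$$A=k[V]\longrightarrow B^G,$$
with kernel $I$. Such data always exist: take for $V^*$ the sum of sufficiently many homogeneous components of $B^G_+$. If $|W|$ is prime to $p$, one can take for $V$ the tangent space to $\tV/G$ at the origin.

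The previous paragraph applies, with $R=B^G$, $S=B^{\tW}$ and $Z=\tV/G$. Let $\varphi:\tV\to Z$ be the quotient map. Its fibres are the $G$-orbits, so $W_{\varphi(x)}=q(\tW_x)$ for $x\in\tV$. The prime divisors of $Z$ are the images $D=\varphi(\tD)$ of the prime divisors of $\tV$. Taking $x$ general in $\tD$ gives
\begin{equation}\label{inertia}
W_D=q(\tW_{\tD}).
\end{equation}
The group $\tW_{\tD}$ is trivial unless $\tD\in\CA(\tW)$.

\begin{thm}\label{main}
Over any field, the following assertions are equivalent:
\begin{itemize}
\item[(i)] $W$ is coregular on $V$;
\item[(ii)] $I=AI^W$, and the map $A^W\to B^{\tW}$ is surjective;
\item[(iii)] the canonical map $\tV/G\to\tV/\tW\times_{V/W}V$ is an isomorphism;
\item[(iv)] for every $H\in\CA(\tW)$, the group $q(\tW_H)$ is coregular on $V$.
\end{itemize}
When they hold, $I$ is generated by a regular sequence of homogeneous invariants. In particular $\tV/G$ is a complete intersection, and $W$ acts trivially on $\Tor_*^A(B^G,k)$.
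\end{thm}

\begin{proof}
Lemma \ref{down} gives (i)$\Rightarrow$(ii). Under (ii) we have $S\otimes_{A^W}A=A/AI^W=R$, which is (iii).

Assume (iii), which says that $\theta$ is bijective. Let $H\in\CA(\tW)$ and $D=\varphi(H)$, and let $\Gs$ be the prime of $S$ below $D$. As $S_\Gs$ is a discrete valuation ring, $R_\Gs$ is free over it. By Lemma \ref{fibre}, $A$ is free over $A^W$ near $\pi(v)$ for general $v\in D$. By Lemma \ref{local}(i) and (\ref{inertia}), the group $W_v=q(\tW_H)$ is coregular. This proves (iv).

Assume (iv). We check the conditions of Theorem \ref{cone}. By Theorem \ref{stc}, the groups $\tW_H$ generate $\tW$, and each $q(\tW_H)$ is generated by reflections of $V$. This gives (a). Since $\tW$ is coregular, $S$ is a direct summand of $B$, and hence of $R$. This is (b). Finally (c) follows from (\ref{inertia}). So (i) holds.

Suppose the four assertions hold. Then $A^W\to B^{\tW}$ is a surjection of graded polynomial algebras. Its kernel $I^W$ is therefore generated by $\dim V-\dim\tV$ homogeneous elements. They generate $I$, whose height is $\dim V-\dim\tV$, so they form a regular sequence in $A$. Their Koszul complex is an equivariant free resolution of $B^G$ with invariant bases. This gives the assertion on $\Tor$.
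\end{proof}

\subsection{Consequences}

\begin{cor}\label{tame}
Suppose $|W|$ is prime to $p$; for example, suppose $p=0$. Then $W$ is a reflection group on $V$ if and only if it acts trivially on $I/A_+I$. In that case $\tV/G$ is a complete intersection.
\end{cor}

\begin{proof}
Taking $W$-invariants is exact, so $A^W\to B^{\tW}$ is surjective. For the same reason, $W$ acts trivially on $I/A_+I$ if and only if $I=I^W+A_+I$. By Nakayama's lemma this means $I=AI^W$, as in \cite[Lemme 3.1]{BBR}. Now apply Theorems \ref{main} and \ref{stc}.
\end{proof}

\begin{rem}
This corollary does not depend on part 3: when $|W|$ is prime to $p$, condition (a) already implies coregularity. In characteristic zero the argument is shorter still. There $B^G$ is free over $B^{\tW}$, and Lemma \ref{fibre} with $\Gs=S_+$ gives (iii)$\Rightarrow$(i) at once. Thus the complete intersection condition can be deleted from the definition of a good normal subgroup \cite[D\'efinition 3.3]{BBR}.
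\end{rem}

The criterion also holds one element at a time. The coregularity of $\tW$ is not used in the next statement.

\begin{prop}\label{element}
Let $w\ne1$ be an element of $W$ of order prime to $p$. Then $w$ is a reflection of $V$ if and only if it is the image of a reflection of $\tW$ and acts trivially on $I/A_+I$.
\end{prop}

\begin{proof}
As above, $w$ acts trivially on $I/A_+I$ if and only if $I$ is generated by $w$-invariants. By (\ref{inertia}), it is the image of a reflection if and only if it fixes pointwise a prime divisor $D$ of $Z$.

Suppose $w$ is a reflection. Lemma \ref{down}, applied to $\langle w\rangle$, shows that $I$ is generated by $w$-invariants. The hyperplane $V^w$ contains $0$ but not $Z$, so it meets $Z$ in a divisor.

Conversely, choose $z\in D$ smooth on both $D$ and $Z$; this is possible since $Z$ is normal. The subspace $T_zZ$ of $V$ is cut out by the differentials at $z$ of invariant generators of $I$. So $w$ acts trivially on $V/T_zZ$. It also acts trivially on the hyperplane $T_zD$ of $T_zZ$. Being semisimple and nontrivial, it is a reflection.
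\end{proof}

In \cite{BBR}, a homomorphism sending each reflection to a reflection or to $1$ is called a \emph{morphism of reflection groups}. For such morphisms the Shephard--Todd--Chevalley theorem survives in every characteristic.

\begin{cor}\label{morphism}
If $q$ is a morphism of reflection groups, then $W$ is coregular on $V$ and $\tV/G$ is a complete intersection. Conversely, if $W$ is coregular of order prime to $p$, then $q$ is a morphism of reflection groups.
\end{cor}

\begin{proof}
The converse follows from Corollary \ref{tame} and Proposition \ref{element}. For the first assertion we check Theorem \ref{main}(iv). Let $T=q(\tW_H)$, which we may assume nontrivial. All its nontrivial elements are reflections.

If two of them, $s$ and $t$, had different hyperplanes and different lines $(s-1)V$ and $(t-1)V$, then $st-1=(s-1)t+(t-1)$ would have rank $2$. It follows that either they all have the same hyperplane, or they all have the same line $L$.

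In the first case, apply Lemma \ref{local}(ii). In the second case, the linear forms vanishing on $L$ are invariant. Take a basis of these forms, together with $\prod_{t\in T}t(y)$ for a linear form $y$ not vanishing on $L$. The degree criterion shows that $T$ is coregular.
\end{proof}

\section{Examples}

In this part $p>0$, and $\tV$ has dimension $2$, with coordinates $X,Y$.

\subsection{The quadric cone}
Let $p$ be odd and $G=\{\pm1\}$. Let $V$ be the tangent space, with coordinates $X_1,X_2,X_3$ mapping to $XY,X^2,Y^2$. The ideal $I$ is generated by $Q=X_1^2-X_2X_3$, which is fixed by all elements of determinant $\pm1$.

By Dickson's theorem \cite[Chapter 8]{Ben}, the invariants of $\SL_2(\BF_p)$ are freely generated by
$$L=X^pY-XY^p\qquad\text{and}\qquad M=(X^{p^2}Y-XY^{p^2})/L.$$
Those of $\{g\in\GL_2(\BF_p)\mid\det g=\pm1\}$ are then generated by $L^2$ and $M$. For both groups, the reflecting hyperplanes are the conjugates of $H=\{X=0\}$.

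\smallskip
Take first $\tW=\SL_2(\BF_p)$. The group $\tW_H$ consists of the substitutions $(X,Y)\mapsto(X,Y+aX)$ with $a\in\BF_p$. For $a\ne0$, such an element acts on $V$ as a Jordan block of size $3$. So $q(\tW_H)$ is nontrivial and contains no reflection, and $W$ is not coregular. Nevertheless $\tV/G$ is a hypersurface and $I=AI^W$. Thus the criterion of \cite{BBR} fails in the modular case, and surjectivity cannot be omitted from Theorem \ref{main}(ii). The other half of (ii) cannot be omitted either, even over $\BC$ \cite[Remarque 3.6]{BBR}.

\smallskip
Now take the larger group for $\tW$. Then $\tW_H$ consists of the substitutions $(X,Y)\mapsto(\pm X,Y+aX)$. Its image has order $2p$ and fixes
$$X_2,\qquad Q,\qquad \prod_{a\in\BF_p}(X_3+2aX_1+a^2X_2).$$
By the degree criterion, this image is coregular. Hence so is $W$, by Theorem \ref{main}. The transvections of $\tW$ are still not sent to reflections. So the converse in Corollary \ref{morphism} fails when $p$ divides $|W|$, and Theorem \ref{main}(iv) must be stated for the groups $\tW_H$ and not for their elements.

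\subsection{The choice of $V$}
Let $\tW$ be the coregular group of substitutions $(X,Y)\mapsto(X,Y+aX)$ with $a\in\BF_{p^2}$. Let $G$ be the subgroup given by $a\in\BF_p$. Then $B^G=k[X,U]$, with $U=Y^p-X^{p-1}Y$, and $a$ sends $U$ to $U+(a^p-a)X^p$.

The group $W$ has order $p$ and acts trivially on the tangent space at the origin. So $\tV/G$ has no equivariant embedding in its tangent space. On the other hand, if $V^*$ is the span of $X$, $X^p$ and $U$, then $W$ acts on $V$ by transvections and is coregular. This is why Theorem \ref{main} is stated for arbitrary $V$.

\begin{rem}
Theorem \ref{main} decides the question for each given embedding. When $p$ divides $|W|$, we do not give an intrinsic criterion for the existence of an embedding on which $W$ is coregular. Nor do we classify the corresponding pairs $(\tW,G)$, as is done over $\BC$ in \cite{BBR}.
\end{rem}

\end{document}
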